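\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\newtheorem{rk}[theo]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Li}{\mathscr{L}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title{Ricci expanders and Poincar\'e-Einstein metrics of prescribed topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the interior of any compact manifold of dimension $n\geq 4$ built from handles of index at most $n-2$ carries both an asymptotically conical expanding gradient Ricci soliton and a conformally compact Einstein metric. This covers the complement of a point in any closed simply connected manifold of dimension at least five. We also obtain cones over the $3$-sphere out of which come arbitrarily many stable expanders that are homeomorphic but pairwise non-diffeomorphic.
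\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}

An \textit{expanding gradient Ricci soliton}, or \textit{expander}, is a complete Riemannian manifold with a function $f$ such that
\begin{equation}\label{eq:egs}
2\Ric(g)+g=\Li_{\nabla^gf}(g).
\end{equation}
It \textit{comes out of the cone} $(C(S),g_C=dr^2+r^2g_S)$ over a closed manifold $(S,g_S)$ if the complement of a compact set can be identified with $\{r>R\}$ so that
\[
|\nabla^{g_C,j}(g-g_C)|=O(r^{-2-j}),\qquad \Big|\nabla^{g_C,j}\Big(\nabla^gf-\frac r2\partial_r\Big)\Big|=O(r^{-1-j}),\qquad j\geq0.
\]
The associated self-similar Ricci flow has the cone as its initial condition. At time zero it replaces the tip by a compact manifold with boundary $S$. The expander is \textit{strictly stable} if the operator
\[
Lh:=\Delta h+\nabla_{\nabla f}h+2\Rm\ast h
\]
on symmetric $2$-tensors has negative spectrum in $L^2(e^fd\mu_g)$.

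Two questions are basic to the resolution of conical singularities by the Ricci flow. Which manifolds can replace the tip of a cone? To what extent does the cone decide which one appears?

Most known answers to the first question depend on a special structure. Cones with non-negative curvature operator are resolved on $\RR^n$ by work of Schulze-Simon \cite{SS} and Deruelle \cite{Der}. K\"ahler expanders live on canonical models of K\"ahler cones \cite{FIK,CDS}, and they are linearly stable by Lavoyer-Thompson \cite{LT}. ODE methods give examples on certain vector bundles over Einstein manifolds and their products, see for instance \cite{DW,AK}. In dimension four, the degree theory of Bamler-Chen \cite{BC} resolves on $\RR^4$ every cone over $\Sp^3$ with non-negative scalar curvature. See also Bamler-Chen-Conlon \cite{BCC} for a non-K\"ahler expander coming out of a K\"ahler cone.

As for the second question, Angenent-Knopf \cite{AK} found cones of dimension at least five with arbitrarily many expanders. Deruelle-Ozuch-Schulze \cite{DOS} showed that an unstable expander is never the only flow coming out of its cone. Deruelle-Schulze \cite{DS} proved that two expanders coming out of the same cone differ by $O(r^{-n}e^{-r^2/4})$ in an integral sense, and that they agree near infinity if the coefficient of this term, the \textit{trace at infinity}, vanishes.

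Both questions have counterparts for \textit{Poincar\'e-Einstein metrics}, i.e.~conformally compact solutions to $\Ric(g)=-(n-1)g$, where a conformal class on the boundary plays the role of the cone. Their deformation theory is well understood \cite{GL,Lee,And2}. New topological types have been obtained through boundary connected sums by Mazzeo-Pacard \cite{MP} and through Dehn filling of hyperbolic manifolds by Craig \cite{Cra}. We do not know of an earlier result allowing general handles of index two or more to be attached.

In this article we show that, in both settings, every handle of index at most $n-2$ can be attached.

\subsection{Main results}

We write $M^\circ$ for the interior of a compact manifold $M$ with boundary. Our first main result is the following existence theorem.

\begin{theo}[Existence]\label{theo-exist}
Let $M$ be a compact manifold of dimension $n\geq4$ with a handle decomposition whose handles have index at most $n-2$. Then there is a smooth metric $\gamma$ on $\partial M$ such that:
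\begin{enumerate}
\item $M^\circ$ carries a strictly stable Poincar\'e-Einstein metric with conformal infinity $[\gamma]$;
\item for all sufficiently large $\lambda$, $M^\circ$ carries a strictly stable expanding gradient Ricci soliton coming out of the cone $(C(\partial M),dr^2+\lambda^2r^2\gamma)$.
\end{enumerate}
\end{theo}

If $n\geq5$ and $M$ is connected, the hypothesis holds exactly when $\partial M$ is non-empty and connected and $\pi_1(\partial M)\to\pi_1(M)$ is onto: see Wall \cite{Wall}. This is the condition $\pi_1(M,\partial M)=0$ under which Anderson \cite{And2} studies the moduli space of Poincar\'e-Einstein metrics. Theorem \ref{theo-exist} says that for $n\geq 5$ this space is never empty.

\begin{coro}\label{coro-exist}
\leavevmode
\begin{enumerate}
\item The complement of a point in any closed simply connected manifold of dimension $n\geq5$ carries a complete Einstein metric. It also carries an expander coming out of a cone over $\Sp^{n-1}$.
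\item Every closed connected manifold of dimension at least $3$ which bounds a compact oriented manifold is the link of the cone of an expander. This includes all closed connected orientable $3$-manifolds.
\item Every open manifold of dimension $n\geq4$ with a proper non-negative Morse function whose critical points have index at most $n-2$ carries a complete Einstein metric.
\end{enumerate}
\end{coro}

Our second main result shows that the cone determines very little of the topology, even among strictly stable expanders.

\begin{theo}[Non-uniqueness]\label{theo-non-unique}
Let $n\geq4$ and $J\geq1$. For each of the following requirements, there is a single $n$-dimensional cone out of which come strictly stable expanders on manifolds $M_0^\circ,\dots,M_J^\circ$ satisfying it.
\begin{enumerate}
\item $M_j=M\,\#\,j(\Sp^2\times\Sp^{n-2})$, where $M$ is any given connected manifold as in Theorem \ref{theo-exist}.
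\item $\pi_1(M_j)=G_j$, where $G_0,\dots,G_J$ are any given finitely presented groups.
\item (For $n=4$.) The link is $\Sp^3$, and the manifolds $M_j^\circ$ are homeomorphic to a K3 surface minus a point and pairwise non-diffeomorphic.
\end{enumerate}
The same holds for Poincar\'e-Einstein metrics with a single conformal infinity.
\end{theo}

The expanders in (3) have the same asymptotic expansion to all orders. Their smooth structures first become visible in the trace at infinity of \cite{DS}: see Remark \ref{rk-trace}.

Both theorems follow from two gluing results. Theorem \ref{theo-handle} attaches a handle to a strictly stable Poincar\'e-Einstein manifold. Theorem \ref{theo-exp} turns such a manifold into an expander.

The main difficulty in the first result is that the core of a handle need not admit any special geometry. We use the black hole metrics \cite{Bir} on the product of a plane with a space form of curvature $\kappa\in[-1,0]$. For $\kappa=-1$ this is hyperbolic space, which matches any Poincar\'e-Einstein metric near a codimension two submanifold of the boundary. For $\kappa=0$ the space form can be replaced, up to a small error, by any sufficiently dilated manifold. We let $\kappa$ vary slowly between these two values. By returning to $\kappa=-1$ along a second, free, boundary of the base, we obtain handles of all indices $1,\dots,n-2$ from this one explicit family.

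Black hole metrics with a fixed parameter were used in gluing constructions by Anderson \cite{And1}, Bamler \cite{Bam} and Fine-Premoselli \cite{FP}. Products of a sphere with a hyperbolic space of slowly varying curvature appear in the work of Ammann-Dahl-Humbert \cite{ADH} on the Yamabe invariant under surgery. The use of scalar barriers for the linearized operator goes back to Graham-Lee \cite{GL}.

Let us mention the limits of these results. The cone is produced by the construction and is not prescribed. For Poincar\'e-Einstein metrics on a given manifold, the conformal infinity cannot be prescribed in general, by Gursky-Han \cite{GH}. Our cones have negative scalar curvature, so they are not those which form at finite time singularities of closed flows. Finally, we leave open the case of handles of index $n-1$.

\subsection{Outline of paper}
Section \ref{sec-setup} collects the facts on conformally compact metrics that we quote and proves a perturbation result, Proposition \ref{prop-pert}, which serves for both gluings. Section \ref{sec-model} introduces the model metrics and proves a Liouville theorem for them. Handles are attached in Section \ref{sec-handle}. In Section \ref{sec-exp} we pass from Einstein metrics to expanders by means of a soliton with one cusp and one conical end. The results stated above are deduced in Section \ref{sec-top}.

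\section{Setup}\label{sec-setup}

Throughout, $n\geq4$, $m:=n-1$ and $\alpha:=\frac12$. It is convenient to normalize the soliton equation as
\begin{equation}\label{eq:sol}
\Ric(g)+mg=\tfrac12\Li_X(g).
\end{equation}
If $X=\nabla^gf$, then $(2mg,f)$ solves \eqref{eq:egs}. The sign of $\Rm\ast h$ is fixed by $\Rm\ast g=\Ric$, so that in constant curvature $-1$,
\begin{equation}\label{eq:hyp}
\langle\Rm\ast h,h\rangle=|h|^2-(\tr h)^2\leq|h|^2.
\end{equation}
Let $P$ be the pointwise largest eigenvalue of $2\Rm\ast$. Given a vector field $X$, we write $\Delta_X:=\Delta+\nabla_X$ and $L:=\Delta_X+2\Rm\ast$. For conformally compact metrics we take $X=0$. Kato's inequality gives, for $\sigma\in\RR$,
\begin{equation}\label{eq:kato}
(\Delta_X+P-\sigma)|h|\geq-|(L-\sigma)h|\qquad\text{on }\{h\neq0\}.
\end{equation}

\subsection{Conformally compact metrics}

Let $\rho$ be a defining function of $\partial M$. We call a smooth metric $g$ on $M^\circ$ \textit{asymptotically hyperbolic} if $\rho^2g$ extends to a $C^{2,\alpha}$ metric on $M$, for which $|d\rho|=1$ along $\partial M$ and which induces a smooth metric $\gamma$ on $\partial M$. The class $[\gamma]$ is the \textit{conformal infinity}. Such a metric is \textit{Poincar\'e-Einstein} if $\Ric(g)=-mg$. It is then \textit{strictly stable} if $L$ has no $L^2$ eigenvalue $\sigma\geq0$. Since the essential spectrum of $L$ lies in $(-\infty,-m^2/4]$, this means that the spectrum of $L$ is negative.

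We quote two results: the first is \cite[Theorem A]{CDLS} and the second is \cite[Theorem C and Proposition D]{Lee}.

\begin{theo}\label{theo-quote}
Let $g$ be asymptotically hyperbolic.
\begin{enumerate}
\item If $g$ is Poincar\'e-Einstein, then for each smooth representative $\gamma$ of the conformal infinity there is a collar $[0,\rho_0)\times\partial M$ in which
\begin{equation}\label{eq:FG}
g=\rho^{-2}\big(d\rho^2+\gamma+\rho^2k_\rho\big),
\end{equation}
where the tensors $(\rho\partial_\rho)^jk_\rho$ are bounded in $C^l(\partial M)$ for all $j,l\geq 0$.
\item For $\sigma\geq0$ and $0<\delta<m$, the operator $L-\sigma:\rho^\delta C^{2,\alpha}\to\rho^\delta C^{0,\alpha}$ is Fredholm of index zero, and its kernel equals its $L^2$ kernel. Here the H\"older norms are those of $g$.
\end{enumerate}
\end{theo}

The collar in (1) is only $C^1$ along the boundary. We use it to define the smooth structure there, which does not change the diffeomorphism type of $M$.

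If $g=\rho^{-2}\bar g$ with $\bar g=d\rho^2+\gamma_\rho$, then
\begin{equation}\label{eq:conf}
\Ric(g)+mg=\Ric(\bar g)+\frac1{2\rho}\Big((n-2)\partial_\rho\gamma_\rho+(\tr_{\gamma_\rho}\partial_\rho\gamma_\rho)\bar g\Big).
\end{equation}
Suppose that $\gamma_\rho$ is smooth up to $\rho=0$ and that $\partial_\rho\gamma_\rho$ vanishes there. Then the righthand side is smooth up to $\rho=0$ and depends continuously on $\bar g$ in the smooth topology. In particular its $g$-norm is $O(\rho^2)$. It is $o(1)\rho^2$ along a sequence of such metrics $\bar g$ converging smoothly to the compactification of an Einstein metric. The same holds for all covariant derivatives.

\subsection{Weighted estimates}

Consider a complete metric $g$, a vector field $X$ and a positive function $w$. We call $(g,X,w)$ \textit{admissible} if:
\begin{itemize}
\item the injectivity radius is bounded from below;
\item $\Rm$, $\nabla X$ and $\nabla\log w$ are bounded together with all their covariant derivatives;
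\item $w$ and $X\cdot\log w$ are bounded.
\end{itemize}
We set $\|h\|_0:=\sup|h|/w$ and $\|h\|_{j,\alpha}:=\|h/w\|_{C^{j,\alpha}}$, and we denote the corresponding H\"older spaces by $C^{j,\alpha}_w$.

\begin{lemma}\label{lemma-mp}
Let $(g,X,w)$ be admissible. Let $q$ be a function on an open set $\Omega$ such that $(\Delta_X+q)w\leq-cw$ for some $c>0$. Let $u$ be continuous on $\overline\Omega$ with $u/w$ bounded from above, and assume that on $\{u>0\}$ it is $C^2$ and satisfies $(\Delta_X+q)u\geq-\eta w$, with $\eta\geq0$. Then
\[
\sup_\Omega\frac uw\leq\max\Big\{\sup_{\partial\Omega}\frac uw,\ \frac\eta c\Big\}.
\]
\end{lemma}

\begin{proof}
Where it is positive, $v:=u/w$ satisfies $\Delta_Yv\geq cv-\eta$ with $Y:=X+2\nabla\log w$. Since $Y$ grows at most linearly, the logarithm of a smoothed distance function gives a proper function $\psi\geq0$ with $\Delta_Y\psi$ bounded. Evaluate at a maximum point of $v-t\psi$ and let $t\to0^+$.
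\end{proof}

The next estimate is of the type proved in \cite{Lun,Der}.

\begin{lemma}\label{lemma-schauder}
If $(g,X,w)$ is admissible, then every tensor $h\in C^{2,\alpha}_{loc}$ satisfies
\[
\|h\|_{2,\alpha}\leq C\big(\|\Delta_Xh\|_{0,\alpha}+\|h\|_0\big),
\]
where $C$ depends only on the type of $h$ and the admissibility bounds. The same is true if a zeroth order term with coefficients bounded in $C^1$ is added to $\Delta_X$.
\end{lemma}

\begin{proof}
Let $\varphi_t$ be the flow of $-X$. For $t\in[-1,0]$, the metrics $\varphi_t^*g$ and the weights $\varphi_t^*w$ are uniformly comparable to $g$ and $w$, with all derivatives. Moreover,
\[
(\partial_t-\Delta_{\varphi_t^*g})\varphi_t^*h=-\varphi_t^*(\Delta_Xh)+\varphi_t^*(\nabla X)\ast\varphi_t^*h.
\]
Apply the interior parabolic Schauder estimate on balls of a fixed radius and evaluate at $t=0$. The bound on the spatial $C^{2,\alpha}$ norm only requires H\"older continuity of the data in space \cite{Bra}.
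\end{proof}

\subsection{A perturbation result}

Given two metrics $g$ and $\hat g$, let $V(g,\hat g)^l:=g^{ab}(\Gamma(g)-\Gamma(\hat g))_{ab}^l$ be the DeTurck vector field.

\begin{prop}\label{prop-pert}
Let $(\hat g_i,\hat X_i,w_i)$ be a sequence of admissible triples with uniform bounds, where $\hat X_i=\nabla^{\hat g_i}\hat f_i$. Let $L_i$ be the associated operators and let $\calE_i:=\Ric(\hat g_i)+m\hat g_i-\nabla^{\hat g_i,2}\hat f_i$. Assume that:
\begin{enumerate}
\item[(i)] $\|\calE_i\|_{0,\alpha}\to0$;
\item[(ii)] along no subsequence are there bounded numbers $\sigma_i\geq0$ and symmetric $2$-tensors $h_i\in C^2_{loc}$ with $\|h_i\|_0=1$ and $\|(L_i-\sigma_i)h_i\|_0\to0$.
\end{enumerate}
Then for large $i$ there is a smooth metric $g_i$ with $\|g_i-\hat g_i\|_{2,\alpha}\to0$ which solves \eqref{eq:sol} with $X_i:=\hat X_i+V(g_i,\hat g_i)$.

Moreover, if $X_i=\nabla^{g_i}f_i$, then the operator $L$ of $(g_i,X_i)$ has no eigentensor in $L^2(e^{f_i}d\mu_{g_i})\cap C^{2,\alpha}_{w_i}$ with non-negative eigenvalue.
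\end{prop}

\begin{proof}
We drop the index $i$. Fix $\sigma_0$, independent of $i$, with $P\leq\sigma_0-1$ and $(\Delta_{\hat X}+P-\sigma_0)w\leq-w$. By (ii) and Lemma \ref{lemma-schauder}, for large $i$,
\begin{equation}\label{eq:apriori}
\|h\|_{2,\alpha}\leq C\|(L-\sigma)h\|_{0,\alpha},\qquad\sigma\in[0,\sigma_0],
\end{equation}
whenever $h\in C^{2,\alpha}_{loc}$ and $\|h\|_0<\infty$.

Given $T\in C^{0,\alpha}_w$, solve $(L-\sigma_0)h=T$ with zero boundary values on an exhaustion by compact domains. By \eqref{eq:kato} and Lemma \ref{lemma-mp}, these problems are uniquely solvable and their solutions satisfy $|h|\leq\|T\|_0w$. Passing to the limit, $L-\sigma_0$ has a right inverse $C^{0,\alpha}_w\to C^{2,\alpha}_w$. By \eqref{eq:apriori} and a Neumann series, we can lower $\sigma$ in steps of a fixed size. Hence $L$ has a uniformly bounded right inverse.

The linearization of $g\mapsto-2\Ric(g)+\Li_{V(g,\hat g)}(g)$ at $\hat g$ is the Lichnerowicz Laplacian $\Delta_L$. Since $\hat X$ is a gradient,
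\begin{equation}\label{eq:lich}
\Delta_Lh+\Li_{\hat X}h-2mh=Lh-\calE\circ h-h\circ\calE.
\end{equation}
The equation for $g=\hat g+h$ is therefore
\begin{equation}\label{eq:nonlin}
Lh=2\calE+\calE\circ h+h\circ\calE+Q(h),
\end{equation}
where $Q(h)$ is a sum of terms $h\ast\nabla^2h$, $\nabla h\ast\nabla h$ and $\Rm\ast h\ast h$ with coefficients depending smoothly on $h$. The vector field $\hat X$ does not enter $Q$. As $w$ is bounded,
\[
\|Q(h)-Q(h')\|_{0,\alpha}\leq C(\|h\|_{2,\alpha}+\|h'\|_{2,\alpha})\|h-h'\|_{2,\alpha}
\]
for small $h$ and $h'$. The contraction principle gives a solution with $\|h\|_{2,\alpha}\leq C\|\calE\|_{0,\alpha}$. It is smooth by elliptic regularity.

If $X$ is a gradient for $g$, the operator $L$ of $(g,X)$ equals $\Delta_{L,g}+\Li_X-2m$. By \eqref{eq:lich}, it differs from that of $(\hat g,\hat X)$ by an operator $C^{2,\alpha}_w\to C^{0,\alpha}_w$ whose norm tends to $0$. So it satisfies \eqref{eq:apriori} as well. Its $L^2$ eigenvalues are at most $\sigma_0$, which proves the last assertion.
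\end{proof}

\section{A Liouville theorem for the model metrics}\label{sec-model}

For $\kappa\in[-1,0]$, let
\[
U_\kappa(\br):=\br^2+\kappa-(1+\kappa)\br^{3-n},\qquad\br\geq1.
\]
Then $U_\kappa(1)=0$ and $U_\kappa'>0$. Let $\br=\br(s,\kappa)$ solve $\partial_s^2\br=\frac12U'_\kappa(\br)$ with $\br=1$ and $\partial_s\br=0$ at $s=0$, so that $(\partial_s\br)^2=U_\kappa(\br)$. Put $A(s,\kappa):=2\partial_s\br/U_\kappa'(1)$. These functions are smooth in $(s,\kappa)$, $\br$ is even in $s$, and $A$ is odd in $s$ with $\partial_sA(0,\kappa)=1$.

Let $(s,\theta)$ be polar coordinates on $\RR^2$. Given a Riemannian manifold $(B^{n-2},b)$ and a smooth \textit{function} $\kappa:B\to[-1,0]$, we obtain a smooth metric on $B\times\RR^2$:
\begin{equation}\label{eq:G}
G(b,\kappa):=ds^2+A(s,\kappa)^2d\theta^2+\br(s,\kappa)^2b.
\end{equation}
With $u:=1/\br$ we have $ds=-u^{-1}(1+\kappa u^2-(1+\kappa)u^{n-1})^{-1/2}du$. Hence $e^{-s}=c(\kappa)u(1+O(u^2))$, smoothly in $(u,\kappa)$. Consequently:
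\begin{equation}\label{eq:even}
\begin{gathered}
e^{-s}\br\text{ and }e^{-s}A\text{ are smooth positive functions of }(e^{-s},\kappa)\text{ near }e^{-s}=0,\\
\text{and their first derivatives in }e^{-s}\text{ vanish at }e^{-s}=0.
\end{gathered}
\end{equation}

Let $(B_\kappa,b_\kappa)$ be the simply connected space form of dimension $n-2$ and constant curvature $\kappa$. Our model is $N_\kappa:=(B_\kappa\times\RR^2,G(b_\kappa,\kappa))$. Set $x:=(1+\kappa)\br^{1-n}\in[0,1]$. In an orthonormal frame with $e_1,e_2$ tangent to $\RR^2$, the curvature operator is diagonal, and for $p\neq q$ with $p,q\geq3$,
\begin{equation}\label{eq:sec}
\begin{gathered}
K_{12}=-\frac{U_\kappa''}2=-1+\frac{(n-2)(n-3)}2x,\qquad K_{1p}=K_{2p}=-\frac{U_\kappa'}{2\br}=-1-\frac{n-3}2x,\\
K_{pq}=\frac{\kappa-U_\kappa}{\br^2}=-1+x.
\end{gathered}
\end{equation}
Thus $N_\kappa$ is Einstein with constant $-m$.

For $\kappa=-1$ we have $\br=\cosh s$, $A=\sinh s$ and $N_{-1}=\HH^n$. More generally, let $\gamma_\Sigma$ be a metric on a manifold $\Sigma^{n-3}$ and let $y>0$. The substitution $\rho=y/\cosh s$, $z=ye^{i\theta}\tanh s$ gives
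\begin{equation}\label{eq:change}
G\Big(\frac{dy^2+\gamma_\Sigma}{y^2},-1\Big)=\frac{d\rho^2+|dz|^2+\gamma_\Sigma}{\rho^2},\qquad y^2=\rho^2+|z|^2,\qquad\br=\frac y\rho.
\end{equation}

\begin{lemma}\label{lemma-barrier}
On $N_\kappa$ one has $P\leq P_\kappa:=2+n(n-3)x$, and for $\delta\in\RR$,
\begin{equation}\label{eq:lap}
\Delta\br^{-\delta}=-\delta\Big((n-1-\delta)+\kappa(n-3-\delta)\br^{-2}+\delta x\Big)\br^{-\delta}.
\end{equation}
In particular,
\begin{equation}\label{eq:super}
(\Delta+P_\kappa)\br^{2-n}=\Big(-(n-4)(1-x)+(n-2)\kappa\br^{-2}\Big)\br^{2-n}\leq0.
\end{equation}
\end{lemma}

\begin{proof}
Write $K_{pq}=-1+xW_{pq}$ for all $p\neq q$, and set $W_{pp}:=0$. By \eqref{eq:hyp},
\[
\langle\Rm\ast h,h\rangle\leq|h|^2+x\sum_{p\neq q}W_{pq}\big(h_{pp}h_{qq}-h_{pq}^2\big).
\]
By \eqref{eq:sec}, $-W_{pq}\leq\frac{n-3}2$. The matrix $(W_{pq})$ has the eigenvalue $0$ on $(1,\dots,1)$ and the eigenvalue $-\frac{(n-2)(n-3)}2$ on $(1,-1,0,\dots,0)$. It has the eigenvalue $-1$ on the $(n-3)$-dimensional space of vectors $(0,0,v)$ whose entries sum to zero. Its trace vanishes, so the remaining eigenvalue is $\frac{n(n-3)}2$. This proves the bound on $P$.

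Identity \eqref{eq:lap} follows from $\Delta\phi(\br)=\br^{2-n}(\br^{n-2}U_\kappa\phi')'$, and \eqref{eq:super} is the case $\delta=n-2$.
\end{proof}

The next proposition is the main result of this section. The exponent $\frac32$ is chosen because $\frac32(n-\frac52)\geq\frac94>2$.

\begin{prop}\label{prop-liouville}
Let $\sigma\geq0$ and $Lh=\sigma h$. Then $h\equiv 0$ in each of the following cases:
\begin{enumerate}
\item $h$ is defined on the upper half-space model $\{\rho>0\}$ of $\HH^n$ and $|h|\leq C\rho^{3/2}$;
\item $h$ is defined on $N_\kappa$, $\kappa\in[-1,0]$, and $|h|\leq C\br^{-3/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (1), $(\Delta+2)\rho^{3/2}\leq-\frac14\rho^{3/2}$. We conclude by \eqref{eq:kato} and Lemma \ref{lemma-mp}, whose proof does not use that $w$ is bounded.

In case (2), \eqref{eq:lap} gives $\br_1>1$ such that $(\Delta+P_\kappa)\br^{-3/2}\leq-\frac18\br^{-3/2}$ on $\{\br>\br_1\}$. Let $\Lambda:=\sup_{\{\br\leq\br_1\}}\br^{n-2}|h|$. Thanks to \eqref{eq:kato} and \eqref{eq:super}, Lemma \ref{lemma-mp} applies to $u=|h|-\Lambda\br^{2-n}$ on $\{\br>\br_1\}$. Hence $|h|\leq\Lambda\br^{2-n}$ on all of $N_\kappa$.

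Suppose that $\Lambda>0$. The isometries of $B_\kappa$ act on $N_\kappa$, preserve $\br$, and act cocompactly on $\{\br\leq\br_1\}$. After replacing $h$ by a limit of its translates, we may therefore assume that $|h|=\Lambda\br^{2-n}$ at some point. The strong maximum principle gives $|h|\equiv\Lambda\br^{2-n}$. With $e:=h/|h|$, we then have
\[
0\geq\frac{(\Delta+P_\kappa)|h|}{|h|}=|\nabla e|^2+\sigma+\big(P_\kappa-2\langle\Rm\ast e,e\rangle\big).
\]
The three terms on the right are non-negative. So $e$ is parallel and $2\langle\Rm\ast e,e\rangle=P_\kappa>0$. But the Ricci identity shows that a parallel symmetric $2$-tensor satisfies $\Rm\ast e=\Ric\circ\, e=-me$. This is a contradiction.
\end{proof}

Together with Theorem \ref{theo-quote}(2), case (1) shows that $\HH^n$ is strictly stable.

\section{Attaching handles}\label{sec-handle}

The aim of this section is the following result.

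\begin{theo}\label{theo-handle}
Let $(M_0,g_0)$ be a strictly stable Poincar\'e-Einstein manifold, possibly disconnected, with conformal infinity $[\gamma]$. Let $M$ be obtained from $M_0$ by attaching a handle of index $k\in\{1,\dots,n-2\}$. Then for all small $\ep>0$, $M^\circ$ carries a strictly stable Poincar\'e-Einstein metric $g_\ep$ such that:
\begin{enumerate}
\item $g_\ep\to g_0$ smoothly on compact subsets of $M_0^\circ$ as $\ep\to0$;
\item the conformal infinity of $g_\ep$ is determined by $(\partial M_0,\gamma)$, the attaching map and $\ep$. It does not depend on the filling $(M_0,g_0)$.
\end{enumerate}
\end{theo}

We prove it for a more general operation. Let $B$ be a compact $(n-2)$-manifold with $\partial B=\Sigma\sqcup\Sigma_+$. Given an embedding $\Sigma\times D^2\subset\partial M_0$, let
\begin{equation}\label{eq:M}
M:=M_0\cup_{\Sigma\times D^2}(B\times D^2).
\end{equation}
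Any of $\Sigma$, $\Sigma_+$ and $M_0$ may be empty.

To recover a handle attached along $\Sp^{k-1}\times D^{n-k}$, take the standard embedding $\Sp^{n-k-2}\times D^2\subset D^{n-k}$. Let $\Sigma:=\Sp^{k-1}\times\Sp^{n-k-2}$, and let $B$ be $D^k\times\Sp^{n-k-2}$ with an open ball removed from its interior. Then $B$ is the union of a collar of $\Sigma$ and one handle $D^k\times D^{n-k-2}$. Thus \eqref{eq:M} attaches $D^k\times(D^{n-k-2}\times D^2)$ by the restriction of the given map to the product of $\Sp^{k-1}$ with a smaller disc. The result is the required manifold.

\subsection{An approximate solution}

Let $\gamma_\Sigma$ be the metric induced by $\gamma$ on $\Sigma=\Sigma\times\{0\}$. After an isotopy, the coordinate $z\in D^2$ comes from the normal exponential map and an orthonormal framing. Then $\gamma$ agrees along $\Sigma$ with $\gamma_0:=|dz|^2+\gamma_\Sigma$. In the collar \eqref{eq:FG}, put $y:=(\rho^2+|z|^2)^{1/2}$ near $\Sigma$. Extend $\rho$ and $y$ to smooth positive functions on $M_0^\circ$ and $M_0\setminus\Sigma$ respectively. Fix a smooth function $\chi:\RR\to[0,1]$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

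We define a metric $\hat g_\ep$ and a weight $w_\ep$ on three pieces.

\smallskip
\noindent\textit{First piece.} On $M_0\setminus\{y<\ep\}$, let $w_\ep:=(\rho/y)^{3/2}$. Let $\hat g_\ep:=g_0$ outside the collar, and inside it let
\[
\hat g_\ep:=\rho^{-2}\Big(d\rho^2+\gamma+\big(1-\chi(y/\ep)\big)(\gamma_0-\gamma)+\chi(\rho/\ep)\rho^2k_\rho\Big).
\]
For $y\leq\ep$ this expression reduces to \eqref{eq:change}.

\smallskip
\noindent\textit{Second piece.} Fix a metric $b$ on $B$ which is a product near the boundary and induces $\gamma_\Sigma$ on $\Sigma$. Let $\gamma_+$ be the metric it induces on $\Sigma_+$. Form
\[
B^\ep:=\big(\Sigma\times[0,3/\ep]\big)\cup B\cup\big(\Sigma_+\times[0,3/\ep]\big),
\]
by gluing $\Sigma\times\{3/\ep\}$ and $\Sigma_+\times\{0\}$ to $\partial B$. Define $b^\ep$ and $\kappa^\ep:=-c^2$ on the three parts by
\begin{align*}
b^\ep&:=d\tau^2+\ep^{-2}e^{2\int_0^\tau c}\,\gamma_\Sigma,&c(\tau)&:=1-\chi(\ep\tau),\\
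b^\ep&:=R^2b,&c&:=0,\\
b^\ep&:=d\tau^2+R^2e^{2\int_0^\tau c}\,\gamma_+,&c(\tau)&:=\chi(\ep\tau).
\end{align*}
Here $R\geq\ep^{-1}$ is the constant which makes $b^\ep$ smooth. On $B^\ep\times\RR^2$, let $\hat g_\ep:=G(b^\ep,\kappa^\ep)$ and $w_\ep:=\br^{-3/2}$. By \eqref{eq:change} with $y=\ep e^{-\tau}$, this continues the first piece smoothly.

\smallskip
\noindent\textit{Third piece.} On $\Sigma_+\times[2/\ep,3/\ep]$, put $y:=e^{3/\ep-\tau}$. There $\kappa^\ep=-1$ and $b^\ep=y^{-2}(dy^2+R_+^2\gamma_+)$ for a constant $R_+\geq R$. Using \eqref{eq:change} again, we add $\Sigma_+\times\{\rho\geq0,\ y\leq1\}$ with the metric
\begin{equation}\label{eq:third}
\hat g_\ep:=\rho^{-2}\big(d\rho^2+|dz|^2+R_+^2\gamma_+\big).
\end{equation}
We set $w_\ep:=(\rho/\tilde y)^{3/2}$, where $\tilde y$ is a fixed smooth positive function of $y$ which is constant near $0$ and equals $y$ for $y\geq\frac12$.

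\smallskip
Compactify $\RR^2$ to a disc with defining function $e^{-s}$. Removing or adding the product of a closed manifold with a half-ball along the boundary does not change the diffeomorphism type. So the union of the three pieces is diffeomorphic to \eqref{eq:M}. The metric $\hat g_\ep$ is asymptotically hyperbolic with a smooth compactification, and its conformal infinity does not involve the filling $(M_0,g_0)$. For fixed $\ep$, the weight $w_\ep$ is comparable to the power $\frac32$ of a defining function of $\partial M$.

The cross-sections of $B^\ep$ and its middle part are dilated by at least $\ep^{-1}$, and all derivatives of $c$ are $O(\ep)$. Therefore:
\begin{equation}\label{eq:slow}
\begin{gathered}
\text{as $\ep\to0$, around any sequence of points, $(b^\ep,\kappa^\ep)$ subconverges}\\
\text{smoothly to $(b_\kappa,\kappa)$ for some constant $\kappa\in[-1,0]$.}
\end{gathered}
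\end{equation}
At the two ends of $B^\ep$ it is understood that $b^\ep$ is prolonged with $c=1$.

\begin{lemma}\label{lemma-error}
Let $\calE_\ep:=\Ric(\hat g_\ep)+m\hat g_\ep$. Then $\sup|\nabla^j\calE_\ep|/w_\ep\to0$ as $\ep\to0$, for every $j\geq0$. Moreover, $\calE_\ep$ extends smoothly to $M$.
\end{lemma}

\begin{proof}
All the bounds below hold for covariant derivatives as well.

On the part of the first piece where $y\geq2\ep$, the tensor $\calE_\ep$ vanishes if $\rho\geq2\ep$. If $\rho\leq2\ep$, then \eqref{eq:conf} gives $|\calE_\ep|=O(\rho^2)=O(\ep^{1/2})w_\ep$.

Where $\ep\leq y\leq2\ep$, dilate $\rho$, $z$ and normal coordinates on $\Sigma$ by $\ep^{-1}$. In the new coordinates the compactified metric converges smoothly to a flat one. Its normal derivative vanishes at the boundary, since $y$ is even in $\rho$. By \eqref{eq:conf}, $|\calE_\ep|=o(1)(\rho/\ep)^2=o(1)w_\ep$.

On the second piece we use \eqref{eq:slow} and the fact that each $N_\kappa$ is Einstein. This gives $|\calE_\ep|=o(1)$ on $\{s\leq1\}$. On $\{s\geq1\}$, property \eqref{eq:even} lets us apply \eqref{eq:conf} with the defining function $e^{-s}$. Hence $|\calE_\ep|=o(1)e^{-2s}=o(1)w_\ep$.

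On the third piece, $\calE_\ep=\Ric(\gamma_+)$ has norm $O(R_+^{-2}\rho^2)=o(1)w_\ep$.

In each region, smoothness up to the boundary follows from \eqref{eq:conf}.
\end{proof}

\subsection{Uniform estimates}

\begin{lemma}\label{lemma-limits}
The triples $(\hat g_\ep,0,w_\ep)$ are admissible with uniform bounds. If $\ep_i\to0$ and $p_i\in M^\circ$, then $(M^\circ,\hat g_{\ep_i},w_{\ep_i}/w_{\ep_i}(p_i),p_i)$ subconverges smoothly to one of the following:
\begin{enumerate}
\item[(a)] the upper half-space $\HH^n$, with a weight at most $C\rho^{3/2}$;
\item[(b)] $N_\kappa$ for some $\kappa\in[-1,0]$, with a weight at most $C\br^{-3/2}$;
\item[(c)] $(M_0^\circ,g_0)$, with a weight at most $C(\rho/y)^{3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that all $p_i$ lie in the same piece. The formulas for the first and third pieces remain valid on the adjacent parts of the second piece where $\kappa^\ep=-1$. These parts have length $1/\ep$, so the junctions need no separate treatment.

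Consider the first piece. If $p_i$ stays in a compact subset of $M_0^\circ$, we obtain (c). Otherwise $\rho(p_i)\to0$, and dilating the coordinates by $1/\rho(p_i)$ gives the upper half-space in the limit. If $(\rho/y)(p_i)\to0$, then $y/y(p_i)\to1$ locally uniformly and we obtain (a). If not, $\Sigma$ converges to an affine subspace and $y/\rho$ converges to the function $\br$ of $N_{-1}$. This is (b).

In the second piece, \eqref{eq:slow} gives (b) if $s(p_i)$ is bounded. If $s(p_i)\to\infty$, then \eqref{eq:slow} and \eqref{eq:even} give (a), with $\rho=e^{s(p_i)-s}$.

In the third piece, $w_{\ep_i}(p_i)$ is comparable to $\rho(p_i)^{3/2}$, and $w_\ep\leq C\rho^{3/2}$ wherever \eqref{eq:third} holds. We obtain (a).

The weights $w_\ep$ are uniformly bounded by their definition. The other admissibility bounds are uniform because every sequence subconverges.
\end{proof}

\begin{prop}\label{prop-uniform}
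For any sequence $\ep_i\to0$, the triples $(\hat g_{\ep_i},0,w_{\ep_i})$ satisfy assumption (ii) of Proposition \ref{prop-pert}.
\end{prop}

\begin{proof}
Suppose that $\|h_i\|_0=1$, $\|(L_i-\sigma_i)h_i\|_0\to0$ and $\sigma_i\to\sigma\geq0$. Choose $p_i$ with $|h_i|(p_i)\geq\frac12w_{\ep_i}(p_i)$. By interior $W^{2,p}$ estimates, $h_i/w_{\ep_i}(p_i)$ subconverges in $C^1_{loc}$ to a solution $h\not\equiv0$ of $Lh=\sigma h$ on one of the spaces of Lemma \ref{lemma-limits}. Its norm is bounded by the limit weight. Cases (a) and (b) contradict Proposition \ref{prop-liouville}.

In case (c), $|h|\leq Cw$ on $M_0^\circ$ with $w:=(\rho/y)^{3/2}$. This weight does not decay along $\Sigma$, so we first improve the bound.

\begin{claim}\label{claim-decay}
$|h|\leq C\rho$ on $M_0^\circ$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-decay}]
Consider the metric \eqref{eq:change} with $\gamma_\Sigma$ flat. By \eqref{eq:lap}, for $\beta\in\{0,1\}$,
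\[
\frac{\Delta(y^\beta w)}{y^\beta w}=-\frac32\Big(n-\frac52\Big)(1-\br^{-2})-3\br^{-2}+\beta(\beta-n+3)\br^{-2}\leq-\frac94.
\]
As $y\to0$, the metric $g_0$ converges to this model after dilation, and $P\to2$. So there is $y_0>0$ such that, for the metric $g_0$,
\[
(\Delta+P)(y^\beta w)\leq-\tfrac18y^\beta w\qquad\text{on }\{y<y_0\},\quad\beta\in\{0,1\}.
\]
Choose $C'$ such that $u:=|h|-C'yw\leq0$ on $\{y\geq y_0\}$. Lemma \ref{lemma-mp} with the weight $w$ gives $u\leq0$ on $\{y<y_0\}$ as well. Finally, $yw=\rho(\rho/y)^{1/2}\leq C\rho$.
\end{proof}

By Claim \ref{claim-decay}, elliptic regularity and Theorem \ref{theo-quote}(2), $h$ lies in $L^2$. This contradicts the strict stability of $g_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-handle}]
By Lemmata \ref{lemma-error} and \ref{lemma-limits} and Proposition \ref{prop-uniform}, we can apply Proposition \ref{prop-pert}. For all small $\ep$ it gives a solution $g_\ep=\hat g_\ep+h$ of \eqref{eq:sol} with $X=V:=V(g_\ep,\hat g_\ep)$, and $\|h\|_{2,\alpha}\to0$.

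Every solution of \eqref{eq:sol} satisfies, by the contracted Bianchi identity,
\begin{equation}\label{eq:bianchi}
\Delta X+\Ric(X)=0.
\end{equation}
Here $V$ is small in $C^1$, so $\Ric(g_\ep)\leq-g_\ep$ and $\Delta|V|^2\geq2|V|^2$. Lemma \ref{lemma-mp} with $w=1$ gives $V=0$. Hence $g_\ep$ is Einstein.

We check the regularity at the boundary as in \cite{GL,Lee}. Fix $\ep$, and let $\rho$ now be a defining function of $\partial M$. By elliptic regularity, $h$ and all its covariant derivatives are $O(\rho^{3/2})$. So \eqref{eq:nonlin} reads $Lh=2\calE_\ep+O(\rho^3)$, where $L$ and all norms are those of $\hat g_\ep$. The tensor $\calE_\ep$ is smooth on $M$, so it has norm $O(\rho^2)$. As $L$ has no indicial root in $(0,m)$, there is a tensor $h_2$, smooth on $M$, with $Lh_2=2\calE_\ep+O(\rho^3)$. By \eqref{eq:apriori} and Theorem \ref{theo-quote}(2), $L$ is an isomorphism for the weights $\rho^{3/2}$ and $\rho^{5/2}$. Therefore $h-h_2$ is $O(\rho^{5/2})$ with all covariant derivatives. It follows that $\rho^2g_\ep\in C^{2,\alpha}(M)$ and that $g_\ep$ has the conformal infinity of $\hat g_\ep$. This proves (2).

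By Theorem \ref{theo-quote}(2), an $L^2$ eigentensor of $g_\ep$ with non-negative eigenvalue lies in $C^{2,\alpha}_{w_\ep}$. So $g_\ep$ is strictly stable by Proposition \ref{prop-pert}. Finally, (1) follows from elliptic regularity, since $\hat g_\ep=g_0$ on any given compact subset of $M_0^\circ$ for small $\ep$.
\end{proof}

\begin{rk}\label{rk-closed}
If $B$ is closed and $M_0$ is empty, the proof gives strictly stable Poincar\'e-Einstein metrics on $B\times\RR^2$. Their conformal infinity is the product of $(B,b)$ with any sufficiently short circle.
\end{rk}

\section{From Einstein metrics to Ricci expanders}\label{sec-exp}

\begin{theo}\label{theo-exp}
Let $(M,g)$ be a strictly stable Poincar\'e-Einstein manifold and let $\gamma$ be a smooth representative of its conformal infinity. Then for all sufficiently large $\lambda$, $M^\circ$ carries a strictly stable expanding gradient Ricci soliton coming out of $(C(\partial M),dr^2+\lambda^2r^2\gamma)$.
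\end{theo}

\subsection{A soliton with a cusp}

The transition from exponential to linear growth is modelled on the following soliton. In dimension three it was found by Ramos \cite{Ram}.

\begin{lemma}\label{lemma-cusp}
There are smooth functions $a>0$ and $F$ on $\RR$ such that the metric $ds^2+a(s)^2g_{\RR^m}$ and the field $X=F(s)\partial_s$ solve \eqref{eq:sol}, and such that, with $H:=a'/a$:
\begin{enumerate}
\item $0<H<1$, $P\leq2$ and $\Delta_X\log a=m$;
\item as $s\to-\infty$, $\log a-s$ and $F$ are $O(e^s)$;
\item there are constants $c_*>0$ and $s_*$ such that, as $r:=s-s_*\to+\infty$,
\[
F-mr=O(r^{-1}),\quad F'-m=O(r^{-2}),\quad\log\frac a{c_*r}=O(r^{-2}),\quad H-\frac1r=O(r^{-3}).
\]
\end{enumerate}
In (2) and (3), all derivatives of each quantity satisfy the same bound as the quantity itself.
\end{lemma}

\begin{proof}
Let $q:=a''/a=H'+H^2$. The radial sectional curvatures are $-q$ and the tangential ones are $-H^2$. Equation \eqref{eq:sol} becomes
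\begin{equation}\label{eq:ode}
H'=m(1-H^2)-FH,\qquad F'=m(1-q).
\end{equation}
The first equation says that $\Delta_X\log a=m$.

The linearization at the fixed point $(H,F)=(1,0)$ has characteristic polynomial $\mu^2+m\mu-2m$. So this point is a saddle whose positive eigenvalue is larger than $1$. We take the branch of its unstable manifold on which $H<1$. Near $s=-\infty$ it satisfies $H'<0$, $F>0$ and $q>0$. After multiplying $a$ by a constant, (2) holds.

The inequalities $H>0$, $H'<0$ and $q>0$ persist. Indeed, by \eqref{eq:ode}:
\begin{itemize}
\item if $H=0$, then $H'=m>0$;
\item if $H'=0$ and $0<H<1$, then $H''=-mH(1-H^2)<0$;
\item if $q=0$ and $H>0$, then $q'=(m-1)H^3>0$.
\end{itemize}
Thus $0<q<H^2<1$, and the solution exists for all $s$. The curvature tensor is $q$ times that of $\HH^n$ plus $H^2-q$ times that of $\RR\times\HH^{m}$. By \eqref{eq:hyp}, $P\leq2H^2$. This proves (1).

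Since $F'\geq m(1-H^2)$ and $H$ decreases, $F$ grows at least linearly. From
\begin{equation}\label{eq:FH}
FH=m-(m-1)H^2-q
\end{equation}
we get $H=O(s^{-1})$, so the curvature is $O(s^{-2})$. Shi's local estimates for the associated Ricci flow show that all derivatives of $q$ and $H^2$ are $O(s^{-2})$ too. Integrating the second equation in \eqref{eq:ode} gives the estimates on $F$. Those on $H$ and $a$ then follow from \eqref{eq:FH}.
\end{proof}

\subsection{Proof of Theorem \ref{theo-exp}}

In the collar \eqref{eq:FG}, put $s:=-\log\rho$. Then $g=ds^2+e^{2s}\gamma+O(e^{-2s})$, with all covariant derivatives. For a large parameter $T$, let
\[
a_T(s):=e^Ta(s-T),\qquad F_T(s):=F(s-T),\qquad r:=s-T-s_*,\qquad\lambda:=c_*e^T.
\]
We define
\[
(\hat g,\hat X):=\begin{cases}
(g,\,0)&\text{where }s\leq T/4\text{ and outside the collar},\\
(ds^2+a_T^2\gamma,\ F_T\partial_s)&\text{where }s\geq T/4+1\text{ and }r\leq e^{4T},\\
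(dr^2+\lambda^2r^2\gamma,\ mr\partial_r)&\text{where }r\geq2e^{4T}.
\end{cases}
\]
In the two gaps we interpolate the logarithm of the warping function and the coefficient of $\partial_s$, using $\chi(s-T/4+1)$ and $\chi(e^{-4T}r)$ respectively. In the first gap we also cut off the remainder $g-ds^2-e^{2s}\gamma$. The field $\hat X$ is the gradient of a function of $s$. Let $\hat a$ be the resulting warping function, so that $\hat a=e^s$ for $s\leq T/4$. Let $w:=\hat a^{-3/2}$, extended to a positive function on $M^\circ$ independently of $T$. By Lemma \ref{lemma-cusp}, the triples $(\hat g,\hat X,w)$ are admissible with uniform bounds.

\begin{claim}\label{claim-hyp}
Assumptions (i) and (ii) of Proposition \ref{prop-pert} hold along any sequence $T\to\infty$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-hyp}]
We estimate $\calE$, the bounds on its derivatives being the same. In the first gap, $|\calE|=O(e^{-2s}+e^{s-T})=O(e^{-T/8})w$. Between the gaps, $\calE=\Ric(\gamma)$ has norm $O(a_T^{-2})=O(e^{-T/8})w$. For $r\geq e^{4T}$, Lemma \ref{lemma-cusp}(3) gives $|\calE|=O(r^{-2})=O(e^{3T/2}r^{-1/2})w=O(e^{-T/2})w$. This proves (i).

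By Lemma \ref{lemma-cusp}, the relations $\Delta_{\hat X}\log\hat a=m$, $|\nabla\log\hat a|\leq1$ and $P\leq2$ hold on $\{s>s_0\}$ up to errors which tend to $0$ as $s_0,T\to\infty$. Since $\frac94-\frac32m+2\leq-\frac14$, we can fix $s_0$ such that for all large $T$,
\[
(\Delta_{\hat X}+P)w\leq-\tfrac18w\qquad\text{on }\{s>s_0\}.
\]
Suppose that $h_i$ and $\sigma_i$ violate (ii). By \eqref{eq:kato} and Lemma \ref{lemma-mp}, for large $i$ the function $|h_i|/w$ attains its supremum $1$ on the fixed compact set $M^\circ\setminus\{s>s_0\}$. In the limit we obtain a solution $h\not\equiv0$ of $Lh=\sigma h$ on $(M^\circ,g)$ with $\sigma\geq0$ and $|h|\leq C\rho^{3/2}$. By Theorem \ref{theo-quote}(2), this contradicts the strict stability of $g$.
\end{proof}

For every large $T$, Proposition \ref{prop-pert} now gives a solution of \eqref{eq:sol}. We fix $T$, multiply the metric by $2m$, divide the vector field by $2m$ and rescale $r$ accordingly. From now on $(g,X)$ denotes the result. It satisfies $2\Ric(g)+g=\Li_X(g)$. Outside a compact set, with $g_C:=dr^2+\lambda^2r^2\gamma$,
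\[
X=\tfrac r2\partial_r+V(g,g_C),\qquad|\nabla^{g_C,j}(g-g_C)|=O(r^{-3/2}),\quad j=0,1,2.
\]

\begin{claim}\label{claim-cone}
For all $j\geq0$, $|\nabla^{g_C,j}(g-g_C)|=O(r^{-2-j})$. Consequently $|\nabla^{g_C,j}(X-\frac r2\partial_r)|=O(r^{-3-j})$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-cone}]
Let $\varphi_t$ be the dilation $r\mapsto r/\sqrt t$. On $\{\frac12<r<2\}$ and for small $t>0$, the metrics $g(t):=t\varphi_t^*g$ solve the Ricci-DeTurck flow with the fixed background $g_C$. This is a system of the form $\partial_tg=g^{ab}\nabla_a\nabla_bg+\Phi(g,\nabla g)$, where $\nabla=\nabla^{g_C}$ and $\Phi$ is smooth. We have $g(t)-g_C=O(t^{3/4})$, $\nabla g(t)=O(t^{1/4})$ and $\partial_tg=O(t^{-1/4})$. So the coefficients $g^{ab}$ are H\"older continuous up to $t=0$, the term $\Phi$ is bounded, and the initial value is smooth. Local $W^{2,1}_p$ and Schauder estimates up to the initial time show that $g(t)$ is smooth up to $t=0$. Hence $|\nabla^j(g(t)-g_C)|\leq C_jt$ on $\{r=1\}$, which is the claim.
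\end{proof}

\begin{claim}\label{claim-grad}
$X$ is a gradient vector field.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-grad}]
Let $\Delta_d=\Delta-\Ric$ be the Hodge Laplacian on one-forms. By \eqref{eq:bianchi}, $\Delta_dX^\flat=-2\Ric(X)$. By the soliton equation, $\Li_XX^\flat=2\Ric(X)+X^\flat$. So $\omega=X^\flat$ solves
\begin{equation}\label{eq:form}
\Delta_d\omega+\Li_X\omega-\omega=0.
\end{equation}

Let $f_0$ be a smooth function equal to $r^2/4$ outside a compact set. By Claim \ref{claim-cone}, $X^\flat-df_0$ and $(\Delta_X-1)f_0$ are bounded with all derivatives. By exhaustion and the maximum principle, there is a bounded solution $u$ of $(\Delta_X-1)u=-(\Delta_X-1)f_0$. Its gradient is bounded by Lemma \ref{lemma-schauder}.

The function $f:=f_0+u$ satisfies $\Delta_Xf=f$, so $df$ solves \eqref{eq:form}. Hence $\omega:=X^\flat-df$ is a bounded solution of \eqref{eq:form}. Since
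\[
\langle\Li_X\omega-\nabla_X\omega,\omega\rangle=\tfrac12\Li_X(g)(\omega,\omega)=\Ric(\omega,\omega)+\tfrac12|\omega|^2,
\]
we get $\Delta_X|\omega|^2\geq|\omega|^2$. Lemma \ref{lemma-mp} with $w=1$ gives $\omega=0$.
\end{proof}

Thus $(g,f)$ is an expander coming out of $g_C$. On such an expander, $L$ has discrete spectrum in $L^2(e^fd\mu_g)$, and its eigentensors decay exponentially with all derivatives: see \cite[Section 2.2]{DOS}. They therefore lie in $C^{2,\alpha}_w$, and strict stability follows from Proposition \ref{prop-pert}. Every large $\lambda$ is of the form $c_*e^T$, which ends the proof. \qed

\section{Existence and non-uniqueness}\label{sec-top}

\subsection{Prescribing the topology}

\begin{proof}[Proof of Theorem \ref{theo-exist}]
Put the hyperbolic metric on each $0$-handle, and attach the other handles one at a time by Theorem \ref{theo-handle}. This proves (1). Part (2) follows from Theorem \ref{theo-exp}.
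\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-exist}]
By \cite{Wall}, if $n\geq5$ and the pair $(M,\partial M)$ is $1$-connected, then $M$ is obtained from a collar of $\partial M$ by attaching handles of index at least $2$. The dual decomposition has handles of index at most $n-2$. This applies to the complement of an open ball in a closed simply connected manifold, which proves (1).

In (2), let $S$ be the given manifold. If $\dim S\geq4$, surgeries on circles make a connected oriented filling of $S$ simply connected, and we argue as before. If $\dim S=3$, then by the Lickorish-Wallace theorem $S$ bounds a manifold with one $0$-handle and otherwise only $2$-handles.

In (3), write the manifold as an increasing union of compact manifolds $M_j$, each obtained from the previous one by adding a collar and one handle. If there are finitely many handles, Theorem \ref{theo-exist} applies. Otherwise we construct inductively strictly stable Poincar\'e-Einstein metrics $g_j$ on $M_j^\circ$ and compact sets $K_j\subset M_j^\circ$. The set $K_j$ is the complement of a thin open collar, and it contains the $g_j$-neighborhood of radius $2$ of $K_{j-1}$. By Theorem \ref{theo-handle}(1), we can attach the next handle away from $K_j$, in such a way that
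\[
\|g_{j+1}-g_j\|_{C^j(K_l,g_l)}\leq2^{-j-2}\qquad\text{for all }l\leq j.
\]
A $0$-handle is added as a disjoint copy of $\HH^n$. Then $K_{j+1}$ is obtained from $K_j$ by adding a collar and the given handle, so $\bigcup_jK_j$ is diffeomorphic to the given manifold. On this union the metrics $g_j$ converge locally smoothly to an Einstein metric. In the limit, the distance from $K_{j-1}$ to $\partial K_j$ is at least $1$ for every $j$. Hence the limit is complete.
\end{proof}

\subsection{Expanders coming out of the same cone}

We call finitely many compact manifolds with identified boundaries \textit{compatible} if they carry strictly stable Poincar\'e-Einstein metrics with the same conformal infinity. Compatibility is preserved under disjoint unions. By Theorem \ref{theo-handle}(2), it is also preserved when the same handle of index at most $n-2$ is attached to each of the manifolds. By Theorem \ref{theo-exp}, compatible manifolds carry strictly stable expanders coming out of the same cone. The following classical examples of non-uniqueness, see \cite{And2}, are our starting point.

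\begin{lemma}\label{lemma-seeds}
\leavevmode
\begin{enumerate}
\item The two fillings $\Sp^1\times D^{n-1}$ and $D^2\times\Sp^{n-2}$ of $\Sp^1\times\Sp^{n-2}$ are compatible.
\item For a primitive vector $v\in\ZZ^m$, let $Z_v\cong D^2\times T^{n-2}$ be the filling of $T^m=\RR^m/\ZZ^m$ in which $v$ bounds a disc. Any finitely many of the $Z_v$ are compatible.
\end{enumerate}
\end{lemma}

\begin{proof}
By Remark \ref{rk-closed}, the product of the unit sphere $\Sp^{n-2}$ with a circle of small length $\ell$ is the conformal infinity of a strictly stable metric on $D^2\times\Sp^{n-2}$. It is also that of the quotient of $\HH^n$ by a translation of length $\ell$, which is the interior of $\Sp^1\times D^{n-1}$. Choose the axis of the translation inside $\{\br=1\}\subset N_{-1}$. By Theorem \ref{theo-quote}(2), an $L^2$ eigentensor on the quotient with non-negative eigenvalue lifts to a tensor which is $O(\br^{-3/2})$. It vanishes by Proposition \ref{prop-liouville}. This proves (1).

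The conformal infinity of $N_0$ is a flat cylinder $\Sp^1\times\RR^{n-2}$. Up to scale we identify it with $\RR^m/\ZZ v$. Its translations extend to isometries of $N_0$, and in this way $\ZZ^m/\ZZ v$ acts freely and properly on $N_0$. The quotient is a Poincar\'e-Einstein metric on $Z_v^\circ$ whose conformal infinity is the standard flat torus. It is strictly stable by the same lifting argument.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-non-unique}]
In each case it suffices to find compatible manifolds $M_0,\dots,M_J$ with the required properties.

(1) Attach a $2$-handle along $\Sp^1\times\{\mathrm{pt}\}$, with the product framing, to the two manifolds of Lemma \ref{lemma-seeds}(1). This shows that the ball is compatible with $\Sp^2\times\Sp^{n-2}$ minus an open ball. Take $J$ copies of this pair and join them to $M$ by $1$-handles. Choosing the second filling in exactly $j$ of the copies gives $M_j$.

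(2) Write all the groups $G_j$ as quotients of one finitely generated free group $\Gamma$, by finite sets of relators $\mathcal R_j$. Start with an orientable $1$-handlebody with fundamental group $\Gamma$. For each word $u\in\bigcup_j\mathcal R_j$, join to it by a $1$-handle one of the two manifolds of Lemma \ref{lemma-seeds}(1), and let $c_u$ be the circle factor in the boundary of that manifold. Then attach a $2$-handle along a loop representing $c_u^{-1}u$. To define $M_j$, choose $D^2\times\Sp^{n-2}$ exactly for the words $u\in\mathcal R_j$. This imposes the relations $c_u=1$ for $u\in\mathcal R_j$, so $\pi_1(M_j)=G_j$.

(3) We use the following facts, see \cite[Section 3.3 and Chapter 8]{GS}. Let $Z$ be the complement of an open tubular neighborhood of a regular fiber in an elliptic K3 surface. It is obtained from $T^2\times D^2$ by attaching $24$ handles of index $2$ along vanishing cycles. Two of these cancel the $1$-handles of $T^2\times D^2$, so $Z$ has one $0$-handle and otherwise only $2$-handles. The logarithmic transform $Y_p$ of multiplicity $p$ is $Z\cup_{T^3}Z_{v_p}$ for some primitive $v_p\in\ZZ^3$. For odd $p$ it is homeomorphic to the K3 surface, and it has exactly $p$ Seiberg-Witten basic classes.

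Let $M_j$ be $Y_{2j+1}$ with the interior of the $0$-handle of $Z$ removed. Turning the handles of $Z$ upside down, we see that $M_j$ is obtained from $Z_{v_{2j+1}}$ by attaching $2$-handles along a framed link in $T^3$ which does not depend on $j$. By Lemma \ref{lemma-seeds}(2), the manifolds $M_0,\dots,M_J$ are compatible, and their boundary is $\Sp^3$.

If $M_j^\circ$ and $M_l^\circ$ are diffeomorphic, then $Y_{2l+1}$ is the connected sum of $Y_{2j+1}$ with a homotopy $4$-sphere. Such a sum does not change the Seiberg-Witten invariants, so $j=l$.
\end{proof}

\begin{rk}\label{rk-trace}
Let $g_j$ and $g_l$ be two distinct expanders from Theorem \ref{theo-non-unique}(3), gauged so that their soliton vector fields agree near infinity. By \cite[Theorem 1.1]{DS}, $r^4e^{r^2/4}(g_j-g_l)$ has a limit in $L^2(\Sp^3)$. This limit is not zero. Otherwise the two metrics would agree near infinity by the same theorem. Being complete, simply connected and real-analytic, the two expanders would then be isometric.
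\end{rk}

\end{document}
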